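\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{{\rm \bf E}}
\newcommand{\Prob}{{\rm \bf P}}
\newcommand{\dR}{{\bf R}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\calE}{{\cal E}}
\newcommand{\step}[2]{\bigskip\noindent\textbf{Step #1:} #2\par\smallskip}

\begin{document}

\title{Subgame-Perfect Sunspot Equilibrium in Two-Player Stochastic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every two-player stochastic game with finitely many states and actions and long-run average payoffs has, for every $\ep>0$, a subgame-perfect $\ep$-equilibrium that uses a public correlation device. Nothing is assumed about the payoffs or the transitions. The proof studies minimal self-generating families of payoffs, and reduces the problem to the construction of a single nontrivial fragment of equilibrium.
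\end{abstract}

\section{Introduction}

A basic question on stochastic games with long-run average payoffs is whether equilibrium can be sustained by credible threats. Mertens and Neyman (1981) showed that zero-sum games have a value, Vrieze and Thuijsman (1989) that two-player absorbing games have $\ep$-equilibria, and Vieille (2000a, 2000b) that all two-player games have them. In the non-zero-sum constructions a player who is caught deviating is held to his min-max value forever, whatever this costs his opponent.

Min-max threats are also used in the results for many players. Solan and Vieille (2002) use them with a device that sends private signals, and Neyman (2026) uses them when mixed actions are observable. Solan and Solan (2018) use them to obtain \emph{sunspot} equilibria, in which the only device is a public random signal, in positive recursive general quitting games. See Solan and Solan (2020) for sunspot equilibria in quitting games, and Simon, Solan, and Tomkowicz (2026) for an application to stopping games.

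Subgame-perfect $\ep$-equilibria are known to exist in special classes. These include repeated games (Aumann and Shapley, 1994), stochastic games whose long-run feasible payoffs and min-max values do not depend on the state, under further conditions (Dutta, 1995), certain quitting and stopping games (Solan and Vieille, 2001, 2003; Mashiah-Yaakovi, 2014), and recursive perfect-information games with nonnegative payoffs (Flesch, Kuipers, Schoenmakers, and Vrieze, 2010). With general Borel payoffs they may fail to exist even when there are two players and information is perfect (Flesch et al., 2014). With average payoffs, existence is listed as open already for perfect-information games (Brice, 2026). We know of no general result for two players, with or without a public signal.

In this paper we prove that \emph{every} finite two-player stochastic game has a subgame-perfect sunspot $\ep$-equilibrium, under both the $\liminf$ and the $\limsup$ of the average payoffs. Thus a public signal suffices to make all threats credible in the setting of Vieille's theorem, which we do not use.

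The main obstacle is that a player may deviate infinitely often, so that it is not enough to deter each deviation separately. The proof has two parts.
\begin{itemize}
\item We show that in a \emph{minimal} self-generating family of payoffs every point generates all the others. If the family contains two points, one higher than the other for both players, then passing back and forth between them yields an equilibrium that a deviator can restart only finitely many times.
\item We show that the family does contain two such points. For this we prove that, whatever payoff is promised for stopping the game, there is a fragment of equilibrium that does more than wait for this payoff.
\end{itemize}

Self-generation is due to Abreu, Pearce, and Stacchetti (1990). The second part uses several known ideas: unilateral and joint exits (Vrieze and Thuijsman, 1989; Vieille, 2000a), rectangular sets of nonabsorbing actions (Solan and Solan, 2018; Solan and Vieille, 2025), punishment by a rare absorbing action (Solan and Vieille, 2003), and public lotteries among rare exits (Solan and Solan, 2020). Other sources are credited where they are used.

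Section~\ref{sec:model} presents the model, the theorem, and the proposition on fragments, and Section~\ref{sec:reduction} derives the theorem from the proposition. Sections~\ref{sec:zero} and~\ref{sec:epochs} prepare the tools for the proof of the proposition, which appears in Section~\ref{sec:proof}. Section~\ref{sec:extensions} lists what remains open.

\section{The Model and Main Results}
\label{sec:model}

\subsection{Stochastic Games}

\begin{definition}
A \emph{two-player stochastic game} is a vector $\Gamma=(S,T,A,B,q,r)$ where
\begin{itemize}
\item $S$ is a finite set of \emph{states}, and $T$ is a finite, possibly empty, set of \emph{terminal states}.
\item $A$ and $B$ are the finite nonempty action sets of Players 1 and 2.
\item $q\colon S\times A\times B\to\Delta(S\cup T)$ is the transition function.
\item $r$ assigns a payoff vector in $\dR^2$ to every $(s,a,b)\in S\times A\times B$ and to every $\omega\in T$.
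\end{itemize}
\end{definition}

In stage $t$ the players, who know the past play and the current state $s^t$, simultaneously choose actions $a^t$ and $b^t$. The stage payoff is $r^t:=r(s^t,a^t,b^t)$, and the next state is drawn from $q(s^t,a^t,b^t)$. If it is a terminal state $\omega$, the play is \emph{absorbed} and the payoff is $f:=r(\omega)$. Otherwise the play goes on. The payoff of player~$i$ on a play that is never absorbed is
\[ f_i:=\liminf_{n\to\infty}\frac1n\sum_{t=1}^n r^t_i \qquad\hbox{or}\qquad f_i:=\limsup_{n\to\infty}\frac1n\sum_{t=1}^n r^t_i. \]
One of the two criteria is fixed for each player. Terminal states are only a convenience, and state-dependent action sets can be modeled by duplicating actions.

For $u\in\dR$ and $\varphi\colon S\to\dR$ we write
\begin{gather*}
p(s,a,b):=q(T\mid s,a,b),\qquad P\varphi(s,a,b):=\sum_{s'\in S}q(s'\mid s,a,b)\varphi(s'),\\
e_i^u(s,a,b):=\sum_{\omega\in T}q(\omega\mid s,a,b)(r_i(\omega)-u).
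\end{gather*}
Thus $e_i^u$ is the expected gain from absorption of a player who would otherwise get $u$. These functions are extended bilinearly to mixed actions, and $s$ is omitted when it is clear. We write $e_i:=e_i^0$, and $e^v_i:=e_i^{v_i}$ for $v\in\dR^2$. Note that $e_i^u=e_i-up$. A mixed action pair $(x,y)$ is \emph{safe at level} $v\in\dR^2$ in state $s$ if
\[ p(x,y)=0,\qquad e_1^v(a,y)\le0\ \ \forall a\in A,\qquad e_2^v(x,b)\le 0\ \ \forall b\in B. \]
A pair that is safe at level $v$ is safe at every higher level. Inequalities between vectors are coordinatewise, and $\one:=(1,1)$.

\subsection{Subgame-Perfect Sunspot Equilibrium}

In the extended game $\Gamma^E$, each stage opens with a public signal that is uniformly distributed on $[0,1]$ and independent of the past. A history ends either with the current state or with the current signal. Strategies are measurable functions of the history.

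\begin{definition}
A strategy pair $\sigma$ in $\Gamma^E$ is a \emph{subgame-perfect sunspot $\ep$-equilibrium} of $\Gamma$ if for every history $h$, every player $i$, and every strategy $\sigma'_i$,
\[ \E_{h,\sigma}[f_i]\ge \E_{h,\sigma_i',\sigma_{-i}}[f_i]-\ep. \]
\end{definition}

\begin{theorem}
\label{thm:main}
Every two-player stochastic game has a subgame-perfect sunspot $\ep$-equilibrium, for every $\ep>0$.
\end{theorem}

\subsection{Schemes}

We assemble equilibria from fragments. A \emph{scheme from} $s\in S$ is a tree that describes how to play from $s$. Each node has a current state in $S$ and is of one of three kinds.
\begin{itemize}
\item At a \emph{lottery}, one of finitely many successors is drawn publicly.
\item At a \emph{stage}, each player is prescribed a mixed action. There is a successor for every action pair, prescribed or not, and every state in $S$ that may follow it.
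\item At a \emph{leaf}, the play stops and the players receive a \emph{label} $\ell\in\dR^2$.
\end{itemize}
The labels are bounded, and from every node only finitely many lotteries occur, almost surely, before the next stage or leaf. \emph{On path} means that both players follow the prescriptions. Let $\Lambda$ be the event that a leaf is reached. The \emph{activity} of a scheme is the on-path probability that no leaf is reached.

Given $\delta\ge0$, define for every node $h$
\[ \overline V_i(h):=\sup \E_h\bigl[\ell_i1_\Lambda+(f_i-\delta)1_{\Lambda^c}\bigr],\qquad
\underline V_i(h):=\E_h\bigl[\ell_i1_\Lambda+(f_i+\delta)1_{\Lambda^c}\bigr]. \]
The supremum is over the strategies of player $i$ when his opponent follows the scheme, and the second expectation is on path.

\begin{definition}
A scheme is a \emph{$(\delta,\eta)$-scheme} if $\overline V_i(h)\le\underline V_i(h)+\eta$ for both players and all nodes $h$. It is a $(\delta,\eta)$-scheme \emph{for} $w\in\dR^2$ if, in addition, $\overline V_i-\eta\le w_i\le\underline V_i+\eta$ at the root, for both players.
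\end{definition}

The tolerance $\delta$ is granted once, at the end of the play, and does not accumulate when schemes are joined. The error $\eta$ does accumulate, and will be sent to 0. A $(\delta,\eta)$-scheme is also a $(\delta',\eta')$-scheme for $\delta'\ge\delta$ and $\eta'\ge\eta$.

A scheme without leaves defines a strategy pair in $\Gamma^E$: one uniform signal performs all the lotteries that precede a stage, and what else the signal reveals is irrelevant to a deviator. So Theorem~\ref{thm:main} follows from the next statement.
\begin{quote}
$(*)$ For every $\eta>0$ and $s\in S$ there is a $(0,\eta)$-scheme from $s$ without leaves.
\end{quote}

\begin{lemma}
\label{lem:compose}
(a) If some leaves of a $(\delta,\eta)$-scheme for $w$ are replaced by $(\delta,\eta')$-schemes for their labels, the result is a $(\delta,\eta+2\eta')$-scheme for $w$.

(b) Let $S_0\subseteq S$, $w\in\dR^2$, and $c>0$. Suppose that for every $\eta>0$ and $s\in S_0$ there is a $(\delta,\eta)$-scheme for $w$ from $s$ in which some leaves, all in $S_0$ and labeled $w$, are marked. Suppose that a marked leaf is reached with probability at most $1-c$ whenever at least one player follows the scheme. Then repeatedly replacing the marked leaves by such schemes yields, for every $\eta>0$, a $(\delta,\eta)$-scheme for $w$ with only unmarked leaves.
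\end{lemma}

\begin{proof}
The payoff $f$ does not depend on any finite prefix of the play. Hence in (a) the replacement raises $\overline V_i$ and lowers $\underline V_i$ by at most $\eta'$ at each old node. In (b), use errors $\eta_n$ with $2\sum_n\eta_n\le\eta$. After each finite number of replacements we have a $(\delta,\eta)$-scheme for $w$. From a given node, the probability of reaching the $n$'th generation tends to 0 uniformly over unilateral deviations, so $\overline V_i$ and $\underline V_i$ converge to their values in the infinite scheme.
\end{proof}

An \emph{edge} is a quadruple $(s,a,b,s')$ with $s'\in S$ and $q(s'\mid s,a,b)>0$. The \emph{size} of a game is the number of states plus the number of edges. We prove $(*)$ by induction on the size, the case $S=\emptyset$ being trivial. To \emph{cut} a state or an edge with label $m$ is to replace it by a terminal state, or a transition to a terminal state, with payoff $m$. This gives a smaller game. A leafless $(0,\eta)$-scheme of that game is a $(0,\eta)$-scheme of $\Gamma$ with all labels equal to $m$.

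\begin{proposition}
\label{prop:active}
Suppose that $(*)$ holds in all games smaller than $\Gamma$. Let $s^*\in S$, $m\in\dR^2$, and $\delta>0$. There is $c>0$ such that for every $\eta>0$ there is a $(\delta,\eta)$-scheme, from some state, whose activity is at least $c$ and whose leaves are all in $s^*$ and labeled $m$.
\end{proposition}

\section{Minimal Families and the Proof of Theorem~\ref{thm:main}}
\label{sec:reduction}

Assume that $(*)$ holds in all games smaller than $\Gamma$. Fix $\delta>0$, and let $R:=\|r\|_\infty+\delta$.

\step{1}{A minimal stable family.}

For a family $K=(K(s))_{s\in S}$ of subsets of $[-R,R]^2$, let $G(K)(s)$ be the set of all $w$ with the following property. For every $\eta>0$ there is a $(\delta,\eta)$-scheme for $w$ from $s$ in which each leaf in a state $s'$ has a label in $K(s')$. The set $G(K)(s)$ is a closed subset of $[-R,R]^2$. The operator $G$ is monotone, and $K\subseteq G(K)$ because the root may be a leaf. By Lemma~\ref{lem:compose}(a), $G(G(K))=G(K)$.

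Call $K$ \emph{stable} if $G(K)=K$ and all the sets $K(s)$ are nonempty. The family of full squares is stable. By monotonicity and compactness, so is the intersection of a chain of stable families. By Zorn's Lemma there is a minimal stable family $K$.

\step{2}{Every point of $K$ generates all of $K$.}

Let $m\in K(s)$, and write $\{(s,m)\}$ for the family that consists of this one point. Cut $s$ with label $m$. The induction hypothesis and compactness show that $G(\{(s,m)\})$ is nonempty in every state. So this family is stable. It is contained in $K$, and therefore
\begin{equation}
\label{eq:generate}
G(\{(s,m)\})=K,\qquad\forall s\in S,\ \forall m\in K(s).
\end{equation}

\step{3}{Some $K(s)$ contains points $w$ and $w'=w+d\one$ with $d>0$.}

Apply Proposition~\ref{prop:active} with any $s^*$, any $m\in K(s^*)$, and tolerance $\delta/2$. Along a sequence $\eta\to0$, the schemes start in the same state $s$, and their values $\underline V$ at the root converge to some $w$. Now raise the tolerance to $\delta$. This does not raise $\overline V_i$, and it raises $\underline V_i$ at the root by at least $d:=c\delta/2$. Hence both $w$ and $w+d\one$ are in $G(K)(s)=K(s)$.

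\step{4}{Removing the leaves.}

By Eq.~\eqref{eq:generate}, for every $\eta\le d/2$ there is a $(\delta,\eta)$-scheme for $w$ from $s$ whose leaves are in $s$ and labeled $w'$. Suppose that player $i$ uses any strategy, and that a leaf is reached with probability $\pi$. Then
\[ w_i+\eta\ \ge\ \pi w'_i-(1-\pi)R\ \ge\ w_i+d-2R(1-\pi), \]
so $\pi\le1-d/(4R)$.

By Eq.~\eqref{eq:generate} again, there are schemes for $w'$ from $s$ whose leaves are in $s$ and labeled $w$. Attach the previous schemes to these leaves, and mark all the new leaves. Lemma~\ref{lem:compose}(b) gives, for every $\eta$, a leafless $(\delta,\eta)$-scheme for $w'$ from $s$. To start in another state, cut $s$ with label $w'$, use the induction hypothesis, and apply Lemma~\ref{lem:compose}(a). A leafless $(\delta,\eta)$-scheme is a $(0,2\delta+\eta)$-scheme, and $\delta$ was arbitrary. This proves $(*)$ for $\Gamma$.

\bigskip
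It remains to prove Proposition~\ref{prop:active}.

\section{Zero-Sum Foundations}
\label{sec:zero}

We state definitions and results for Player 1; those for Player 2 are symmetric.

For $u\in\dR$, consider the zero-sum game with the payoffs of Player 1, in which he has an additional action that ends the game with payoff $u$. Denote its $\lambda$-discounted value by $u+d_\kappa$, where $\kappa:=\lambda/(1-\lambda)$. Shapley's equation reads
\begin{equation}
\label{eq:shapley}
(1+\kappa)d_\kappa(s)=\max\Bigl\{0,\ {\rm val}\bigl[\kappa(r_1-u)+e_1^u+Pd_\kappa\bigr](s)\Bigr\}.
\end{equation}
For small $\kappa$, $d_\kappa(s)$ is a convergent series in a fractional power of $\kappa$ (Bewley and Kohlberg, 1976). The limit of the discounted values of a finite zero-sum stochastic game is its value under both of our criteria (Mertens and Neyman, 1981).

We say that $u$ \emph{holds} Player 1 if $\lim_{\kappa\to0}d_\kappa(s)=0$ for every $s\in S$. If $u$ holds him then so does every $u'>u$, because raising the outside option by $u'-u$ raises the value by at most this amount. A number above all payoffs holds him, and a number below all payoffs does not.

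The first lemma is the construction of Mertens and Neyman (1981). We include the proof because we need the estimate (b).

\begin{lemma}
\label{lem:mn}
Suppose that $u$ holds Player 1, and let $\gamma>0$. There are a strategy of Player 2 and a constant $L$ such that the following hold for every initial state and every strategy of Player 1.
\begin{itemize}
\item[(a)] After every nonabsorbed history, and for every bounded stopping time $\tau$,
\[ \E\bigl[(f_1-u)1_{\{\hbox{\rm\scriptsize absorption by }\tau\}}\bigr]\le\gamma. \]
\item[(b)] $\E\bigl[\sup_{n\ge0}\sum_{t\le n}(r_1^t-u-\gamma)\bigr]\le L$, where the sum stops at absorption.
\end{itemize}
\end{lemma}

\begin{proof}
There is $\beta\in(0,1]$ such that $d_\kappa=O(\kappa^\beta)$ and $\partial d_\kappa/\partial\kappa=O(\kappa^{\beta-1})$. For a large $M$ define
\[ c_1:=M,\qquad c_{t+1}:=\max\{M,\ c_t-(r_1^t-u-\gamma)\},\qquad \kappa_t:=c_t^{-1-\beta}. \]
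In stage $t$, Player 2 plays optimally in the matrix game in Eq.~\eqref{eq:shapley} with $\kappa=\kappa_t$. Put $\Theta(c):=c^{-\beta}/\beta$. Uniformly as $M\to\infty$,
\[ \Theta(c_{t+1})-\Theta(c_t)\le\kappa_t(r_1^t-u-\gamma)+o(\kappa_t),\qquad
\|d_{\kappa_{t+1}}-d_{\kappa_t}\|=O(\kappa_tc_t^{-\beta^2})=o(\kappa_t). \]
Let $Y_t:=d_{\kappa_t}(s^t)+\Theta(c_t)$, with $d_{\kappa_t}(s^t)$ replaced by $f_1-u$ upon absorption, when the process is stopped. By Eq.~\eqref{eq:shapley} and these estimates, if $M$ is large then before absorption
\[ 0\le Y_t\le\gamma,\qquad \E_t[Y_{t+1}]\le Y_t-\gamma\kappa_t/2. \]
Optional stopping gives (a). Since $Y$ is bounded, $\E\sum_t\kappa_t$ is bounded too. The counter is truncated at $M$ only when $c_t$ is within a constant of $M$, and then $\kappa_t$ is bounded below. So the expected number of truncations is bounded. Finally, $\sum_{t\le n}(r_1^t-u-\gamma)$ equals $c_1-c_{n+1}\le0$ plus the amounts truncated, which gives (b).
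\end{proof}

The second lemma adapts the argument for easy initial states of Thuijsman and Vrieze (1991).

\begin{lemma}
\label{lem:guarantee}
Suppose that $u$ does not hold Player 1. For each $s\in S$ let $B^c(s)\subseteq B$ be nonempty, with $e_1^u(s,a,b)\le0$ for all $a\in A$ and $b\in B^c(s)$. Then there are $\bar u>u$, a nonempty set $S_1\subseteq S$, mixed actions $x(s)$, and a function $\varphi\colon S_1\to\dR$ such that for every $s\in S_1$:
\begin{itemize}
\item[(a)] $e_1^{\bar u}(s,x(s),b)\ge0$ for all $b\in B$.
\item[(b)] $q(S_1\mid s,x(s),b)=1$ and $(r_1+P\varphi)(s,x(s),b)\ge\bar u+\varphi(s)$ for all $b\in B^c(s)$.
\end{itemize}
Moreover, $S_1$ can be taken strongly connected under the transitions in (b).
\end{lemma}

\begin{proof}
Let $D_\kappa:=\max_sd_\kappa(s)$ and $\bar u:=u+\lim D_\kappa>u$. Put $\varphi_\kappa:=(d_\kappa-D_\kappa)/\kappa\le0$. Along a sequence $\kappa\to0$, $\varphi_\kappa$ converges to some $\varphi\colon S\to[-\infty,0]$, and optimal actions $x_\kappa$ of Player 1 in Eq.~\eqref{eq:shapley} converge to some $x$. The set $S_1:=\{\varphi>-\infty\}$ is nonempty. For $s\in S_1$ we have $u+d_\kappa(s)\to\bar u$, so for small $\kappa$ Eq.~\eqref{eq:shapley} gives
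\[ \tfrac1\kappa\, e_1^{u+D_\kappa}(s,x_\kappa,b)+(r_1+P\varphi_\kappa)(s,x_\kappa,b)\ \ge\ u+d_\kappa(s)+\varphi_\kappa(s),\qquad\forall b\in B. \]
Multiplying by $\kappa$ and using $\varphi_\kappa\le0$ yields (a). Let $b\in B^c(s)$. Then $0\le e_1^{\bar u}(x,b)\le-(\bar u-u)p(x,b)$, so $p(x,b)=0$. The first term in the display is nonpositive, and dropping it yields (b) in the limit. Finally, replace $S_1$ by a minimal nonempty subset that is closed under the transitions in (b).
\end{proof}

We also use the following consequence of the method of Martin (1998).

\begin{theorem}[Flesch and Solan, 2024, Sections 3 and 4.2]
\label{thm:fs}
Consider a finite stochastic game with bounded Borel payoffs $F_i$. Let $v_i(h)$ be the min-max value of player $i$ after the history $h$, and let $\gamma>0$. There are functions $D_i$ on the histories, with $v_i-\gamma\le D_i\le v_i$, that have the following property. Suppose that after each history $\sigma$ plays a Nash equilibrium of the one-shot game whose payoff is the expectation of $D$ at the next history. Then $\E_{h,\sigma}[F_i]\ge v_i(h)-\gamma$ for all $i$ and $h$.
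\end{theorem}

\section{Building Schemes from Epochs}
\label{sec:epochs}

In this section the game is arbitrary, and $\delta\ge0$ and $w\in\dR^2$ are fixed. Constants in $O(\cdot)$ depend only on the game, on $\delta$, and on the fixed vectors and weights.

\begin{definition}
An \emph{$\eta$-epoch at level $w$} is a $(\delta,\eta)$-scheme for $w$ in which some leaves labeled $w$ are called \emph{failures}, and the on-path probability of a failure is at most $\eta$. The epoch is \emph{bounded} if the sums $\sum_{t\le n}(r^t_i-w_i-\delta)$, taken over its stages, are bounded above, uniformly over $n$, $i$, and all plays.
\end{definition}

\subsection{Removing Failures}

The next lemma is the two-player case of the theorem of Alon, Gunby, He, Shmaya, and Solan (2024), with their proof.

\begin{lemma}
\label{lem:blame}
In an $\eta$-epoch one can blame one of the players at each failure, by a lottery, so that the following holds. Whatever strategy one player uses, if his opponent follows the epoch then the opponent is blamed with probability at most $\sqrt\eta$.
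\end{lemma}

\begin{proof}
Let $\sigma$ be the prescribed pair and $F$ the set of failures. For any pair $\sigma'$, put $\mu_1:=\Prob_{\sigma'_1,\sigma_2}$ and $\mu_2:=\Prob_{\sigma_1,\sigma'_2}$. The probability of a node is a product of one factor for each player and one for chance, so $\mu_1(h)\mu_2(h)=\Prob_\sigma(h)\Prob_{\sigma'}(h)$. By the Cauchy--Schwarz inequality, $\sum_{h\in F}\min\{\mu_1(h),\mu_2(h)\}\le\sqrt\eta$. Hence some $\phi\in[0,1]^F$ satisfies
\[ \sum_{h\in F}\bigl[\phi(h)\mu_1(h)+(1-\phi(h))\mu_2(h)\bigr]\le\sqrt\eta. \]
The sum is affine and continuous in $\phi$, which ranges over a compact convex set. It is affine in $(\mu_1,\mu_2)$, which ranges over a convex set by Kuhn's Theorem. By the minimax theorem, one $\phi$ serves for all $\sigma'$. Blame Player 2 with probability $\phi(h)$.
\end{proof}

We say that Player 1 is \emph{controlled} at level $w$ if one of the following holds.
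\begin{itemize}
\item[(T)] \emph{Threat.} We are given a label $\ell$ with $\ell_1\le w_1$.
\item[(H)] \emph{Holding.} We have $\delta>0$, the epochs are bounded, and $w_1+\delta/2$ holds Player 1. Every state has a pair that is safe at level $w+\delta\one$. Every element $x$ of
\[ X(s):=\{x\in\Delta(A)\colon e_1^{w_1+\delta}(s,x,b)\ge0\ \ \forall b\in B\} \]
satisfies $e_2^{w_2+\delta}(s,x,b)\le0$ for all $b\in B$.
\item[(N)] \emph{No gain.} Player 2 satisfies (T). In all epochs he is prescribed the same stationary strategy, and against it $f_1\le w_1$ almost surely on the nonabsorbed plays.
\end{itemize}

\begin{lemma}
\label{lem:glue}
Suppose that there are $\eta$-epochs at level $w$ from every state for every $\eta>0$, and that both players are controlled. Then for every $\eta>0$, an epoch with sufficiently small error can be continued after its failures so as to become a $(\delta,\eta)$-scheme for $w$. Its leaves are leaves of epochs that are not failures, and leaves with the labels given in (T).
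\end{lemma}

\begin{proof}
Fix a small $\mu>0$, and choose $\eta_k\in(0,1)$ with $\sum_k\sqrt{\eta_k}\le\mu$. Under (H) take also $\mu\le\delta/2$. Play an $\eta_1$-epoch. After the $k$'th failure, blame a player as in Lemma~\ref{lem:blame}, punish him, and play an $\eta_{k+1}$-epoch.

\smallskip
\noindent\emph{The punishment of Player 1.} Under (N) nothing is done. Under (T) we stop with label $\ell$ with probability $\mu$. Under (H) the punishment lasts at most $H_k$ stages, where $H_k$ is chosen below, and each stage is of one of two kinds.
\begin{itemize}
\item If $X(s)\ne\emptyset$, Player 1 is prescribed an element of $X(s)$. Player 2 follows the strategy of Lemma~\ref{lem:mn}, with $u=w_1+\delta/2$ and $\gamma=\eta_k$, started at the beginning of the punishment.
\item If $X(s)=\emptyset$, the minimax theorem gives $y'$ with $e_1^{w_1+\delta}(a,y')<0$ for all $a$. The players are prescribed $(x,(1-\mu)y+\mu y')$, where $(x,y)$ is safe at level $w+\delta\one$, and the punishment ends. Call this stage a \emph{tremble}. Whatever Player 1 does, it absorbs with probability at least a constant times $\mu$.
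\end{itemize}

Evaluate a punishment as a scheme whose end is a leaf labeled $w$. We claim that at each of its nodes
\begin{equation}
\label{eq:punish}
\overline V_1\le w_1+\eta_k,\qquad \overline V_2\le w_2+O(\mu),\qquad \underline V\ge w-O(\mu)\one.
\end{equation}
Only (H) needs an argument. The first bound follows from Lemma~\ref{lem:mn}(a) and the choice of $y'$. The second holds because every action $x$ prescribed to Player 1 satisfies $e_2^{w_2+\delta}(x,\cdot)\le0$. For the third, elements of $X(s)$ satisfy $e_1^u\ge\delta p/2$. By Lemma~\ref{lem:mn}(a), the on-path probability of absorption in stages of the first kind is therefore at most $2\eta_k/\delta$. A tremble adds at most $\mu$.

\smallskip
\noindent\emph{Plays with infinitely many epochs.} Let Player 1 use any strategy. We show that $f_1-\delta\le w_1$ almost surely on these plays. Under (N) this is assumed. By the Borel--Cantelli Lemma, Player 2 is blamed finitely often. So under (T) these plays have probability 0.

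Under (H), almost surely there are finitely many trembles against Player 1, so eventually every punishment is of Player 1 and lasts exactly $H_k$ stages. Let $L_k\ge1$ bound the sums in the $k$'th epoch, and also the expectation in Lemma~\ref{lem:mn}(b) for $\gamma=\eta_k$. By Markov's inequality and Borel--Cantelli, eventually all partial sums of $r_1^t-w_1-\delta$ in the $k$'th punishment are at most $2^kL_k$. Choose
\[ H_{k-1}\ \ge\ k\sum_{j\le k}(1+2^j)L_j. \]
At any time in the $k$'th epoch or punishment, the total sum of $r_1^t-w_1-\delta$ is then at most $H_{k-1}/k$ plus a constant that depends on the play, while at least $H_{k-1}$ stages have passed. Hence the $\limsup$ of the averages is at most $w_1+\delta$.

\smallskip
\noindent\emph{The values.} Start at the beginning of an epoch, and let Player 1 use any strategy. Relative to $w_1$, his expected gain is at most $\eta_k$ in the $k$'th epoch and at most $\eta_k$ in his own $k$'th punishment. The $k$'th punishment of Player 2 contributes $O(\sqrt{\eta_k})$. Summing over $k$ and using the previous paragraph, we get $\overline V_1\le w_1+O(\mu)$, and likewise for Player 2. Also $\underline V\ge w-O(\mu)\one$ there, since on path the epoch fails with probability at most $\mu$. By Eq.~\eqref{eq:punish}, bounds of the same form hold at every failure and at every node of a punishment. Thus continuing after the failures raises $\overline V_i$ and lowers $\underline V_i$ by $O(\mu)$ inside each epoch, and we have a $(\delta,O(\mu))$-scheme for $w$.
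\end{proof}

\subsection{Two Kinds of Epochs}

\emph{Travel at level $w$} is possible if for all $s,s'\in S$ and $\eta>0$ there is a scheme from $s$, of bounded duration and with all labels $w$, such that $\overline V_i\le w_i+\eta$ and $\underline V_i\ge w_i-\eta$ at every node, and which on path stops in $s'$ with probability at least $1-\eta$. This is the case if some stationary pair is safe at level $w$ in every state and induces an irreducible Markov chain.

A pair $(x,y)$ in some state is \emph{$\gamma$-diffuse at level $v$} if $0<p(x,y)\le\gamma$, if $e_1^v(a,y)\le\gamma$ and $e_2^v(x,b)\le\gamma$ for all $a$ and $b$, and if these quantities are at least $-\gamma$ for the actions in the supports of $x$ and $y$. Its \emph{exit payoff} is $e(x,y)/p(x,y)\in\dR^2$. Let $\calE(v)$ be the compact set of limits of exit payoffs of $\gamma$-diffuse pairs, in all states, as $\gamma\to0$.

\begin{lemma}
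\label{lem:exit}
Suppose that travel at level $w$ is possible, and let $\|v-w\|_\infty\le\delta$. Let $(z^k)_{k\in I}$ be finitely many points of $\calE(v)$. Let $(\ell^k)_{k\in J}$ be finitely many labels, each either tied to a state or available in all states. Suppose that positive weights $(\alpha_k)_{k\in I\cup J}$ sum to 1 and satisfy
\begin{equation}
\label{eq:balance}
\sum_{k\in I}\alpha_k(z^k-v)+\sum_{k\in J}\alpha_k(\ell^k-w)=0.
\end{equation}
Then for every $\eta>0$ there are bounded $\eta$-epochs at level $w$ from every state, whose leaves are failures and the given labels. On path, the probability of absorption is within $\eta$ of $\sum_{k\in I}\alpha_k$, and that of the $k$'th label is within $\eta$ of $\alpha_k$.

If the $k$'th label is available in all states, then under any strategies its probability is at least $\alpha_k$ times the total probability of the other given labels.
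\end{lemma}

\begin{proof}
Fix a small $\zeta>0$, a large $N$, and then a small $\gamma>0$. For $k\in I$ choose a $\gamma$-diffuse pair $(x^k,y^k)$ whose exit payoff is within $\gamma$ of $z^k$, and let $p_k$ be its absorption probability. For $k\in J$ let $p_k:=\gamma$. Put $\rho:=(\sum_k\alpha_k/p_k)^{-1}\le\gamma$.

The epoch consists of at most $n:=\lceil N/\rho\rceil$ rounds. In each round a lottery selects $k$ with probability $\rho\alpha_k/p_k$. The players travel to the state that belongs to $k$, if there is one, with an error much smaller than $\zeta/n$. If $k\in I$ they then play $(x^k,y^k)$ once. If $k\in J$ the play stops with label $\ell^k$ with probability $\gamma$.

Each player has an account, initially 0. If $k\in I$ and the realized actions are $(a,b)$, we add $(e_1^v(a,y^k),e_2^v(x^k,b))$ to the accounts. If $k\in J$ we add $\gamma(\ell^k-w)$. A failure is declared if a travel stops in the wrong state, if after a round one of the accounts is outside $[-\zeta,\zeta]$, or after $n$ rounds.

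Evaluate absorption under $(x^k,y^k)$ by $r(\omega)+w-v$, which is within the tolerance of $r(\omega)$. When the opponent follows the epoch, the increment of a player's account is his expected gain relative to $w_i$ in that step, given his action. All increments are at most $O(\gamma)$, and on path they are at least $-O(\gamma)$. Hence at every node
\[ \overline V_i\le w_i+3\zeta+O(\gamma),\qquad \underline V_i\ge w_i-3\zeta-O(\gamma). \]

On path, apart from the travel errors, the rounds are independent and identically distributed. Each ends the play through index $k$ with probability $\rho\alpha_k$. By Eq.~\eqref{eq:balance}, the mean increment of an account is $O(\gamma\rho)$. Since $|e_i^v|=O(p)$, its mean absolute value is $O(\rho)$, so its second moment is $O(\gamma\rho)$. By Kolmogorov's inequality, the probability that an account leaves $[-\zeta,\zeta]$ within $n$ rounds tends to 0 with $\gamma$. The probability of surviving $n$ rounds is at most $e^{-N}$. This proves all claims but the last.

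For the last claim, in each round a label that needs no travel ends the play with probability $\rho\alpha_k$, and the other labels together with probability at most $\rho$.
\end{proof}

\begin{lemma}
\label{lem:stall}
Suppose that for every $\gamma>0$ there is a strategy pair in $\Gamma$ from the state $s$ with the following properties.
\begin{itemize}
\item[(i)] After every nonabsorbed history, the prescribed pair $(x,y)$ satisfies $p(x,y)\le\gamma$, $e_1^w(a,y)\le\gamma$, and $e_2^w(x,b)\le\gamma$ for all $a$ and $b$.
\item[(ii)] With probability at least $1-\gamma$, the play is not absorbed and $\|f-w\|_\infty\le\gamma$.
\end{itemize}
Then for every $\eta>0$ there is an $\eta$-epoch at level $w$ from $s$ whose only leaves are failures. If $\delta>0$ and the average payoffs converge to $w$ almost surely, the epoch can be taken bounded.
\end{lemma}

\begin{proof}
By regularity of the measure, the event in (ii) contains a closed set $F$ of probability at least $1-2\gamma$. Under the additional assumption, we can choose $F$ so that the sums $\sum_{t\le n}(r_i^t-w_i-\delta)$ are uniformly bounded above on it. Follow the given pair, and let $(x^t,y^t)$ be the prescription in stage $t$. Declare a failure when the history has no extension in $F$, or when one of the sums
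\[ \sum_tp(a^t,y^t),\qquad\sum_tp(x^t,b^t),\qquad\sum_tp(x^t,y^t) \]
exceeds $\sqrt\gamma$. On path each sum has expectation at most $\gamma$, so a failure has probability $O(\sqrt\gamma)$.

Every infinite play of the epoch is in $F$. From any node, the gain of Player 1 from absorption is the expectation of $\sum_te_1^w(a^t,y^t)$. The terms before the first sum exceeds $\sqrt\gamma$ add up to $O(\sqrt\gamma)$, and there is at most one more term, which is at most $\gamma$. The same holds for Player 2. On path, absorption has probability at most $\sqrt\gamma+\gamma$ from any node. Thus $\overline V_i\le w_i+O(\sqrt\gamma)$ and $\underline V_i\ge w_i-O(\sqrt\gamma)$ at every node.
\end{proof}

\subsection{When One Player Is Committed}

Let $u$, $B^c$, $S_1$, and $x$ be as in Lemma~\ref{lem:guarantee}, with $S_1$ strongly connected. Assume that
\begin{equation}
\label{eq:commit}
p(s,x(s),b)>0,\qquad\forall s\in S_1,\ \forall b\notin B^c(s).
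\end{equation}
Given $\ell\in\dR^2$, we define two kinds of \emph{options} of Player 2, each with a payoff vector.
\begin{itemize}
\item A \emph{recurrent option} is a recurrent class in $S_1$ under $x$ and a pure stationary strategy with values in the sets $B^c(s)$. Its payoff is the long-run average in this class. By Lemma~\ref{lem:guarantee}(b), it gives Player 1 at least $\bar u$.
\item An \emph{exit option} is a state $s\in S_1$ together with an action $b\notin B^c(s)$. Its payoff is $e(s,x(s),b)+(1-p(s,x(s),b))\ell$.
\end{itemize}

\begin{lemma}
\label{lem:commit}
Let $z$ be the payoff of an option that is best for Player 2, and suppose that $z_1\ge\max\{u,\ell_1\}$. There is $c>0$ such that for every $\eta>0$ and $s\in S_1$ there is a $(0,\eta)$-scheme for $z$ from $s$ whose labels all equal $\ell$, whose activity is at least $c$, and in which Player 1 is always prescribed $x$.
\end{lemma}

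\begin{proof}
Let $\Gamma'$ be the game on $S_1$ obtained by cutting, with label $\ell$, the edges that leave $S_1$ and the edges with $b\notin B^c(s)$. We work in $\Gamma'$ with tolerance 0, so that the resulting schemes are schemes in $\Gamma$. In $\Gamma'$, the pair $(x(s),y)$ is safe at level $z$ for every $y\in\Delta(B^c(s))$. Indeed, $z_1\ge\max\{u,\ell_1\}$, and no exit option gives Player 2 more than $z_2$. Let $y$ be uniform on $B^c(s)$. The chain under $(x,y)$ is irreducible, so travel at level $z$ is possible.

If the best option is an exit option $(s,b)$, the pairs $(x(s),(1-\kappa)y+\kappa b)$ show that $z\in\calE(z)$, and Lemma~\ref{lem:exit} provides epochs. If it is recurrent, let Player 2 follow it inside its class and play $y$ elsewhere; then Lemma~\ref{lem:stall} provides epochs.

Player 1 is controlled by (T), with the label $\ell$. On a nonabsorbed play of $\Gamma'$, Player 2 faces a communicating Markov decision process. The $\limsup$ of his average payoff is almost surely at most that of his best recurrent option (see Puterman, 1994, Chapter 9; apply the martingale law of large numbers to the optimality equation). So he is controlled by (N), and Lemma~\ref{lem:glue} applies. As $\eta\to0$, the activity in $\Gamma$ tends to $p(s,x(s),b)>0$ for an exit option and to 1 for a recurrent option.
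\end{proof}

\section{Proof of Proposition~\ref{prop:active}}
\label{sec:proof}

Subtracting $m$ from all payoffs, we assume that $m=0$. Suppose that the proposition fails. An \emph{active family} is a family of $(\delta,\eta)$-schemes, one for each $\eta>0$, whose labels are all 0 and whose activities are bounded away from 0. Its leaves may be in any states. A pair is called \emph{safe} if it is safe at level 0. Player $i$ is \emph{free} if 0 holds him.

\step{1}{There is no active family, and first consequences.}

Cut $s^*$ with label 0, and take the $(0,\eta)$-schemes that the induction hypothesis provides. The part of a scheme below any node is itself a scheme. As the proposition fails, the activities of all these parts tend to 0 uniformly as $\eta\to0$. So these are schemes for 0, with an error that tends to 0, and they can be attached to any leaf labeled 0 outside $s^*$. Attaching them does not lower the activity. Hence there is no active family.

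We can now repeat the argument with any state $s'$ in place of $s^*$, and obtain:
\begin{quote}
(R) For all $s,s'\in S$ and $\eta>0$ there is a scheme from $s$ that stops, with label 0, at the first visit to $s'$. From every node, its activity is at most $\eta$, and no player can obtain more than $\eta$, even if he may stop the play at any time with payoff 0.
\end{quote}
The last clause holds because returning to the scheme is worth nearly 0. We record three consequences.
\begin{itemize}
\item[(C.1)] Travel is possible at every level $w\ge-\delta\one$. Truncate the scheme in (R) after many stages, and label all leaves by $w$. The upper bound holds because $f_i-\delta-w_i\le f_i$.
\item[(C.2)] In each state, every Nash equilibrium of the bimatrix game $(e_1,e_2)$ is nonabsorbing, hence safe. Otherwise, playing it once and stopping would give an active family. In particular, every state has a safe pair.
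\item[(C.3)] We have $p(s,a,b)\in\{0,1\}$ for all $s,a,b$. Otherwise cut the edges that start with $(s,a,b)$, with label 0. The induction hypothesis gives schemes whose activity is at least $p(s,a,b)$.
\end{itemize}

\step{2}{Let $(x^0,y^0)$ be safe in $s$. If $u>0$ and $e_1^u(s,x,b)\ge0$ for all $b$, then $(x,y^0)$ is safe. The same holds with the players exchanged.}

We have $0\le e_1^u(x,y^0)\le-u\,p(x,y^0)$, so $p(x,y^0)=0$. Suppose that $e_2(x,b)>0$ for some $b$. Choose $b$ that maximizes $e_2(x,b)/p(x,b)$ among the actions with $p(x,b)>0$, and let $z:=e(x,b)/p(x,b)$. Then $z\ge0$. The pairs $(x,(1-\kappa)y^0+\kappa b)$ are $O(\kappa)$-diffuse at level $z$, so $z\in\calE(z)$. Lemma~\ref{lem:exit} gives epochs at level $z$ whose activity tends to 1. Both players are controlled by (T), with the label 0. Lemma~\ref{lem:glue} then gives an active family, a contradiction.

\step{3}{For every $z$ in the convex hull of $\calE(0)$ there is a player $i$ who is not free and has $z_i<0$.}

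Suppose not, and write $z$ as a convex combination of points of $\calE(0)$. Choose $\alpha_0\in(0,1)$ so close to 1 that $w:=\frac{1-\alpha_0}{\alpha_0}z$ satisfies $\|w\|_\infty\le\delta/2$. Apply Lemma~\ref{lem:exit} with $v=0$, giving total weight $1-\alpha_0$ to these points and weight $\alpha_0$ to the label 0. We obtain bounded epochs at level $w$ whose activity tends to $1-\alpha_0$.

A player with $z_i\ge0$ is controlled by (T), with the label 0. A player with $z_i<0$ is free, so $w_i+\delta/2\ge0$ holds him. By (C.2) and Step 2 he is controlled by (H). Lemma~\ref{lem:glue} gives an active family, a contradiction.

\step{4}{At least one player is free.}

For $\alpha\ge0$, let $U_1(\alpha,s)\ge0$ be the value of the zero-sum game of Section~\ref{sec:zero} with $u=0$, after $\alpha$ is subtracted from the stage payoffs but not from the terminal payoffs. Player 2 can follow the scheme in (R) until the play reaches a state where this value is minimal, and then play near-optimally. Hence $U_1(\alpha,s)=U_1(\alpha)$ does not depend on $s$. It is continuous in $\alpha$. It vanishes for large $\alpha$, since Player 2 can play his part of a safe pair in every state. Define $U_2$ likewise.

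Suppose that neither player is free, so $U_i(0)>0$. Given $\gamma>0$, choose $\alpha_i\ge0$ with $0<U_i(\alpha_i)<\gamma$; these numbers are bounded independently of $\gamma$. As the value is positive in all states, Eq.~\eqref{eq:shapley} shows that it is also the value without the outside option. Let $F_i:=f_i$ on absorbed plays and $F_i:=f_i-\alpha_i$ on the others. Theorem~\ref{thm:fs} gives a pair $\sigma$ with
\begin{equation}
\label{eq:accept}
\E_{h,\sigma}[F_i]\ge-\gamma\qquad\hbox{for both players and all nonabsorbed histories } h.
\end{equation}
After each such history, $\sigma$ plays an equilibrium of a bimatrix game that is within $\gamma$ of $(e_1,e_2)$. By (C.2) and compactness, its absorption probability is $o(1)$ as $\gamma\to0$, uniformly in $h$. So it is either nonabsorbing or $o(1)$-diffuse at level 0, and in both cases $e_1(a,y)\le o(1)$ and $e_2(x,b)\le o(1)$ for all $a$ and $b$.

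Fix an initial state. Suppose first that $\sigma$ absorbs almost surely, along a sequence $\gamma\to0$. Its payoff is then an average of exit payoffs of $o(1)$-diffuse pairs. By Eq.~\eqref{eq:accept}, the convex hull of $\calE(0)$ contains a point $z\ge0$. This contradicts Step 3.

Otherwise, for all small $\gamma$ there is $g\in\dR^2$ such that the event ``no absorption, and $\|f-g\|_\infty\le\gamma$'' has positive probability. By L\'evy's zero-one law, its conditional probability after some history $h$ is at least $1-\gamma$. By Eq.~\eqref{eq:accept}, $g\ge-O(\gamma)\one$. Along a subsequence, the last state of $h$ is constant and $g\to w\ge0$. Lemma~\ref{lem:stall} gives epochs at level $w$ from this state. Preceding them by travel, with arrival in the wrong state counted as a failure, we get epochs from every state whose activity tends to 1. Both players are controlled by (T), and Lemma~\ref{lem:glue} gives an active family, a contradiction.

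\step{5}{Both players are free.}

Suppose that Player 2 is free and Player 1 is not. By Step 3, every $z\in\calE(0)$ has $z_1<0$. In a given state write $B(x):=\{b\colon p(x,b)=0\}$ and $A(y):=\{a\colon p(a,y)=0\}$.

We claim that if $(x,y)$ is safe and $b\in B(x)$, then $(x,b)$ is safe. If not, put $y_t:=(1-t)y+tb$, and let $t<1$ be the largest number for which $(x,y_t)$ is safe. There is $a$ with $e_1(a,y_t)=0$ and $e_1(a,y_{t+\kappa})>0$ for $\kappa>0$. The pairs $((1-\kappa)x+\kappa a,\,y_{t+\kappa})$ are $O(\kappa)$-diffuse at level 0, and their exit payoff is positive for Player 1. So some $z\in\calE(0)$ has $z_1\ge0$, which is impossible.

In each state $s$ choose a safe pair $(x^0,y^0)$ for which $B(x^0)$ has the largest cardinality, and put $B^c(s):=B(x^0)$. By the claim, Lemma~\ref{lem:guarantee} applies with $u=0$; let $S_1$ and $x$ be as in that lemma. For $s\in S_1$, the pair $(x(s),y^0)$ is safe by Step 2, and $B(x(s))\supseteq B^c(s)$. By maximality the two sets are equal, which is Eq.~\eqref{eq:commit}. With $\ell=0$, every option of Player 2 gives Player 1 at least 0. So Lemma~\ref{lem:commit} gives an active family, a contradiction.

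\step{6}{The rectangular structure.}

By Steps 3 and 5, $\calE(0)=\emptyset$. Let $(x,y)$ be safe, and suppose that $e_1(a,y)=0=e_2(x,b)$. The pair $((1-\kappa)x+\kappa a,\,(1-\kappa)y+\kappa b)$ is nonabsorbing, since otherwise it would be $O(\kappa)$-diffuse. Consequently, for every safe pair $(x,y)$,
\begin{equation}
\label{eq:rect}
p=0\hbox{ on }A(y)\times B(x),\qquad\hbox{and}\qquad e_1(a,y)<0\ \ \forall a\notin A(y).
\end{equation}

In each state $s$ fix a safe pair $(x^0,y^0)$. Call the elements of $A^c(s):=A(y^0)$ and $B^c(s):=B(x^0)$ \emph{continue actions}, and the other actions \emph{exits}. Pairs of continue actions are nonabsorbing.

Let $y\in\Delta(B^c(s))$ be such that $(x^0,y)$ is safe. Then $A(y)=A^c(s)$ by Eq.~\eqref{eq:rect}, so $e_1(a,y)<0$ for every exit $a$. Hence the set of such $y$ is open in $\Delta(B^c(s))$. It is also closed and nonempty, so it is all of $\Delta(B^c(s))$. The same argument applies to Player 2. Together with (C.3), this shows that \emph{an exit played against a continue action absorbs with probability 1, and gives the exiting player a negative expected payoff.}

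Let $S_0$ be a minimal nonempty set of states that is closed under pairs of continue actions. Let $\Gamma_0$ be the game on $S_0$ in which every nonabsorbing pair of two exits is made absorbing, with payoff $\delta\one$. From now on we work in $\Gamma_0$. In all the schemes below, at each stage at least one player is prescribed only continue actions. So the new terminal state is never reached on path from any node, and it is worth 0 in the computation of $\overline V_i$. Replacing it by a leaf labeled 0 turns such a scheme into a scheme in $\Gamma$ with the same values and activity. It therefore suffices to find an active family of such schemes in $\Gamma_0$.

\step{7}{One outcome for each player.}

Let $\rho_i<0$ be the highest expected payoff of player $i$ when he exits against a continue action in a state of $S_0$. If he has no exit there, put $\rho_i:=-\infty$. At every level $w\ge\rho$, all pairs of mixed continue actions are safe, and travel is possible.

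We define a vector $z^1$, the \emph{outcome} of Player 1, and put $\theta_1:=z^1_1$. There are two types.
\begin{itemize}
\item[(E)] Suppose that $\rho_1>-\infty$ and that $\rho_1+\delta/2$ holds Player 1. Let $z^1:=e(s,a,b)$, where the exit $a$ and the continue action $b$ attain $\rho_1$. Mixing $a$ with small probability into a continue action shows that $z^1\in\calE(w)$ for every $w\ge\rho$ with $w_1=\rho_1$.
\item[(G)] Otherwise there is a real $u\ge\rho_1$ that does not hold Player 1, while $u+\delta/2$ does. Apply Lemma~\ref{lem:guarantee} to $u$ and the sets $B^c(s)$. The strategy $x$ is nonabsorbing against continue actions, so it uses only continue actions. Hence exits of Player 2 absorb surely against it. So Eq.~\eqref{eq:commit} holds, the options do not depend on $\ell$, and each gives Player 1 at least $u$. Let $z^1$ be the payoff of an option that is best for Player 2. Lemma~\ref{lem:commit} provides schemes for $z^1$ with any label $\ell$ that satisfies $\ell_1\le\theta_1$.
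\end{itemize}
Define $z^2$ and $\theta_2:=z^2_2$ symmetrically. In both types, $\theta_i\ge\rho_i$, and $\theta_i+\delta/2$ holds player $i$. Moreover, $\theta_i<0$. In type (E) this is because $\rho_i<0$. In type (G), if $\theta_i\ge0$ then Lemma~\ref{lem:commit} with $\ell=0$ gives an active family.

At every level $w\ge\theta$, both players are controlled by (H), provided that the epochs are bounded. Indeed, an element of $X(s)$ contains no exit, because exits against continue actions give less than $w_1+\delta$. Against it, the exits of Player 2 give him at most $\rho_2\le w_2$. The safe pairs in (H) are taken to be pairs of continue actions.

\step{8}{The case that $z^1\ge\theta$ or $z^2\ge\theta$.}

Say that $w:=z^1\ge\theta$. In type (E) we have $w\in\calE(w)$. If $z^1$ comes from an exit option $(s,b)$, then $w_2\le\rho_2\le\theta_2\le w_2$. Mixing $b$ with small probability into a continue action, against $x(s)$, again shows that $w\in\calE(w)$. In these two cases Lemma~\ref{lem:exit} applies.

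If $z^1$ comes from a recurrent option, follow the option inside its class, and let both players mix uniformly over their continue actions elsewhere. The averages converge to $w$ from every state, and Lemma~\ref{lem:stall} applies.

In all cases we get bounded epochs at level $w$ whose only leaves are failures. Lemma~\ref{lem:glue} gives leafless schemes, and hence an active family.

\step{9}{The remaining case.}

Now $z^1=(\theta_1,z^1_2)$ with $z^1_2<\theta_2$, and $z^2=(z^2_1,\theta_2)$ with $z^2_1<\theta_1$. The vectors $z^1-\theta$ and $z^2-\theta$ point along the two negative half-axes, while both coordinates of $0-\theta$ are positive. So there are positive weights $\alpha_0,\alpha_1,\alpha_2$ that sum to 1 and satisfy
\[ \alpha_0(0-\theta)+\alpha_1(z^1-\theta)+\alpha_2(z^2-\theta)=0. \]
Apply Lemma~\ref{lem:exit} with $v=w=\theta$. The label 0 is available in all states. An outcome of type (E) is used as a point of $\calE(\theta)$. An outcome of type (G) is used as a label, tied to a state from which Lemma~\ref{lem:commit} provides schemes for it. By Lemma~\ref{lem:glue} we get $(\delta,\eta)$-schemes for $\theta$ from every state, whose leaves are labeled 0 or by outcomes of type (G).

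To each leaf of the latter kind attach a scheme from Lemma~\ref{lem:commit} with $\ell=\theta$, and mark the leaves of the attached schemes. By the last claim of Lemma~\ref{lem:exit}, applied to each epoch, a marked leaf is reached with probability at most $1/(1+\alpha_0)$, whatever the players do. Lemma~\ref{lem:compose}(b) removes the marked leaves and leaves only the label 0.

On path, with probability close to $1-\alpha_0$, the first epoch either absorbs or passes to a scheme from Lemma~\ref{lem:commit}, whose activity is bounded away from 0. So we have an active family. This final contradiction proves Proposition~\ref{prop:active}, and with it Theorem~\ref{thm:main}.

\section{Extensions}
\label{sec:extensions}

Our result leaves three questions open.

(a) \emph{The public signal.} We do not know whether Theorem~\ref{thm:main} holds without it. Section~\ref{sec:reduction} introduces no lotteries of its own, but Step 9 relies on a public lottery among the label 0 and the two outcomes.

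(b) \emph{More players.} Section~\ref{sec:reduction} applies to any number of players, and to any bounded Borel payoffs that do not depend on finite prefixes of the play. In those models, too, existence would follow from the analogue of Proposition~\ref{prop:active}. Our proof of the proposition uses that there are two players, notably in the punishment (H), where the punisher randomizes alone.

(c) \emph{Uniformity.} The theorem concerns the payoff of the infinite play. We do not claim that the same strategies are $\ep$-equilibria in all sufficiently long finite games.

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Abreu D., Pearce D., and Stacchetti E. (1990) Toward a theory of discounted repeated games with imperfect monitoring. \emph{Econometrica} 58.
\item Alon N., Gunby B., He X., Shmaya E., and Solan E. (2024) Identifying the deviator. \emph{Ann. Appl. Probab.} 34.
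\item Aumann R.J. and Shapley L.S. (1994) Long-term competition: a game-theoretic analysis. In \emph{Essays in Game Theory}, Springer.
\item Bewley T. and Kohlberg E. (1976) The asymptotic theory of stochastic games. \emph{Math. Oper. Res.} 1.
\item Brice L. (2026) The weak negotiation function. arXiv:2611.34442.
\item Dutta P.K. (1995) A folk theorem for stochastic games. \emph{J. Econom. Theory} 66.
\item Flesch J., Kuipers J., Mashiah-Yaakovi A., Schoenmakers G., Shmaya E., Solan E., and Vrieze K. (2014) Non-existence of subgame-perfect $\ep$-equilibrium in perfect information games with infinite horizon. \emph{Int. J. Game Theory} 43.
\item Flesch J., Kuipers J., Schoenmakers G., and Vrieze K. (2010) Subgame perfection in positive recursive games with perfect information. \emph{Math. Oper. Res.} 35.
\item Flesch J. and Solan E. (2024) Stochastic games with general payoff functions. \emph{Math. Oper. Res.} 49; arXiv:2208.12096.
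\item Martin D.A. (1998) The determinacy of Blackwell games. \emph{J. Symbolic Logic} 63.
\item Mashiah-Yaakovi A. (2014) Subgame perfect equilibria in stopping games. \emph{Int. J. Game Theory} 43.
\item Mertens J.-F. and Neyman A. (1981) Stochastic games. \emph{Int. J. Game Theory} 10.
\item Neyman A. (2026) Lim-average equilibrium in stochastic games. arXiv:2612.15000.
\item Puterman M.L. (1994) \emph{Markov Decision Processes}. Wiley.
\item Simon R.S., Solan E., and Tomkowicz G. (2026) Multiplayer stopping games with a conditionally atomless filtration. arXiv:2611.07184.
\item Solan E. and Solan O.N. (2018) Sunspot equilibrium in positive recursive general quitting games. arXiv:1803.00878.
\item Solan E. and Solan O.N. (2020) Quitting games and linear complementarity problems. \emph{Math. Oper. Res.} 45.
\item Solan E. and Vieille N. (2001) Quitting games. \emph{Math. Oper. Res.} 26.
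\item Solan E. and Vieille N. (2002) Correlated equilibrium in stochastic games. \emph{Games Econom. Behav.} 38.
\item Solan E. and Vieille N. (2003) Deterministic multi-player Dynkin games. \emph{J. Math. Econom.} 39.
\item Solan E. and Vieille N. (2025) Undiscounted equilibrium in positive recursive absorbing games with non-rectangular absorption structure. arXiv:2512.04306.
\item Thuijsman F. and Vrieze O.J. (1991) Easy initial states in stochastic games. In \emph{Stochastic Games and Related Topics}, Kluwer.
\item Vieille N. (2000a) Two-player stochastic games I: a reduction. \emph{Israel J. Math.} 119.
\item Vieille N. (2000b) Two-player stochastic games II: the case of recursive games. \emph{Israel J. Math.} 119.
\item Vrieze O.J. and Thuijsman F. (1989) On equilibria in repeated games with absorbing states. \emph{Int. J. Game Theory} 18.
\end{list}

\end{document}
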